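\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\injrad}{injrad}
\DeclareMathOperator{\minvol}{MinVol}
\DeclareMathOperator{\essminvol}{ess-MinVol}
\DeclareMathOperator{\e}{\mathbf{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CPb}{\overline{\mathbb{C}P}{}^2}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{Minimal volume of Einstein 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Song showed that the essential minimal volume of a closed Einstein $4$-manifold, or of a closed complex surface of nonnegative Kodaira dimension, is comparable to its Euler characteristic. We give a simpler proof. It yields the same bounds for Gromov's minimal volume, as Song had conjectured. For Einstein manifolds, the upper bound rests on a conformal change of metric and one integration by parts. It uses neither collapsing theory nor the structure theory of Ricci limit spaces.
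\end{abstract}

\maketitle

\section*{Introduction}

How small can a closed manifold $M$ be made if its curvature has to stay bounded? The answer is by definition Gromov's \emph{minimal volume} \cite{Gro82},
$$\minvol(M):=\inf\{\Vol(M,g);\quad |\sec_g|\leq 1\}.$$
Song \cite{Song} obtained a smaller invariant by counting only the volume of the thick part $M^{(g)}_{>\delta}:=\{\injrad_g>\delta\}$. This is the \emph{essential minimal volume}
$$\essminvol(M):=\lim_{\delta\to0}\ \inf\{\Vol(M^{(g)}_{>\delta},g);\quad |\sec_g|\leq 1\}.$$
He proved the bounds below for $\essminvol$ and conjectured them for $\minvol$. We prove both statements at once.

\begin{theo}\label{main}
Let $M$ be a closed $4$-manifold which carries an Einstein metric, or a closed complex surface of nonnegative Kodaira dimension, and let $\e(M)$ be its Euler characteristic. Then, for a universal constant $C>0$,
$$C^{-1}\e(M)\leq \essminvol(M)\leq \minvol(M)\leq C\e(M).$$
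\end{theo}

The middle inequality is obvious, the first is Lemma \ref{lower}, and the last is proved in Theorems \ref{einstein} and \ref{surfaces}.

Here is the idea for an Einstein metric $g$. If $r$ is a smooth curvature scale, then $r^{-2}g$ has bounded curvature. Its volume can be huge, because an annulus in a flat cone $\R^4/\Gamma$ turns into a long cylinder. We show that nothing else goes wrong. The distance to the tip of a flat cone is characterized by the equations
$$\Delta r^2=8,\qquad \Delta r^{-2}=0,\qquad \Rm=0.$$
We choose $r$ so that the Laplacian comparison theorem applies to it. Integrating $\Delta r^{-2}$ over $M$ then bounds the total error in these equations by $C\e(M)$ (Proposition \ref{key}). Hence, outside a set of volume at most $C\e(M)$, the conformal metric consists of almost round cylinders, and we shorten them. Collapsed and noncollapsed regions are treated alike.

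As far as we know, the proof in \cite{Song} is the only earlier one. It relies on the codimension $4$ theorem of Cheeger--Naber \cite{CN15}, on an extension of that theory to orbifolds, and on a uniform collapsing construction built from the $N$-structures of Cheeger--Fukaya--Gromov \cite{CFG92}. Song remarks that a combinatorial argument could replace the first of these. None of the three is used here, and neither is the $\epsilon$-regularity theorem of Cheeger--Tian \cite{CT06}. Our upper bound for Einstein manifolds needs only comparison geometry, interior elliptic estimates and smooth compactness.

Several ingredients are borrowed. Conformal rescaling by the curvature scale goes back to Cheeger--Gromov \cite{CG85} and is also used in \cite{Song}. The division into bodies and necks appears in Anderson--Cheeger's finiteness theorem for noncollapsed manifolds \cite{AC91}. Recognizing a cone from $\Delta r^2=8$ and Bochner's formula is a smooth case of an argument of Cheeger--Colding \cite{CC96}. The lower bound is proved essentially as in \cite{Song}, by the chopping method of \cite{CG91}. For complex surfaces we follow the case division of \cite{Song} and use constructions of LeBrun \cite{LeB99,LeB01}. What is new is Proposition \ref{key} and its use in place of the structure theories.

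\section{Definitions and first properties}

\subsection{Conventions and classical facts}
The manifold $M$ is connected. The letters $c,C$ denote positive constants which may change from line to line, and are universal unless we say otherwise. We write $N_s(Y)$ for the open $s$-neighborhood of a set $Y$, and $|\Rm|$ for the full tensor norm. By scaling, a metric on a closed $4$-manifold with $|\sec|\leq C$ and volume $V$ shows that $\minvol\leq C^2V$. The Chern--Gauss--Bonnet formula reads
\begin{equation}\label{cgb}
32\pi^2\e(M)=\int_M\big(|\Rm|^2-4|\mathring{\Ric}|^2\big).
\end{equation}
We use the following facts in dimension $4$.
\begin{enumerate}[label=(F\arabic*)]
\item If $|\nabla^k\Rm|\leq\Lambda$ on $B(x,s)$ for $0\leq k\leq m$, with $s\leq1$, then the coefficients of $\exp_x^*g$ on the ball of radius $s$ in $T_xM$ are bounded in $C^m$ in terms of $\Lambda$ and $m$ (see \cite{Ham95}).
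\item If $M$ is closed and $|\sec_g|\leq1$, there is a metric $g'$ with $\frac12g\leq g'\leq 2g$ and $|\nabla^k\Rm_{g'}|\leq C_k$ for all $k\geq0$ \cite{BMR84,Shi89}.
\item If $M$ is closed, $|\sec|\leq\Lambda$ and $\Vol B(x,1)\geq v$, then $\injrad(x)\geq c(\Lambda,v)>0$ \cite{CGT82}.
\item For every $\Lambda$ there is $v>0$ such that a closed manifold with $|\sec|\leq\Lambda$, all of whose unit balls have volume less than $v$, has zero Euler characteristic \cite{CG86,CG90}.
\end{enumerate}
Facts (F2)--(F4) are needed only for the two lemmas of this section.

\subsection{The lower bound}

\begin{lemme}\label{lower}
Every closed $4$-manifold satisfies $|\e(M)|\leq C\essminvol(M)$.
\end{lemme}

\begin{proof}
Let $|\sec_g|\leq1$. We work with the metric $g'$ of (F2) and put $Y:=\{x;\ \Vol B(x,1)\geq v\}$, where $v$ is fixed below. We first find a smooth function $F$ such that, with constants independent of $v$,
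\begin{equation}\label{chop}
F<0\text{ on }Y,\quad F>0\text{ off }N_2(Y),\quad \|F\|_{C^2}\leq C,\quad |F|+|\nabla F|\geq c.
\end{equation}

For any set $P$, mollifying the indicator function of $N_{3/2}(P)$ in the tangent spaces gives a function $\beta_P:M\to[0,1]$ with $\|\beta_P\|_{C^5}\leq C$, equal to $1$ on $N_1(P)$ and to $0$ off $N_2(P)$. Fix a small universal $s\in(0,1)$ such that in normal coordinates of radius $2s$ the metric is within a factor $2$ of the Euclidean one. Take a maximal $s$-separated set and split it into at most $C$ classes, each $5$-separated. Sard's theorem and the compactness of $C^5\subset C^4$ show that for every $\eta>0$ there is $\eta'\in(0,\eta)$ with the following property: if $\|G\|_{C^5}\leq C$ on the closed Euclidean $4$-ball of radius $s$, then $|G+b|+|\nabla G|\geq\eta'$ on that ball for some constant $b\in[-\eta,\eta]$.

Start from $F=1-2\beta_Y$. At step $j$, add $\sum_p b_p\beta_{\{p\}}$, where $p$ runs over the $j$-th class and $|b_p|\leq\eta_j$, so as to get $|F|+|\nabla F|\geq c\eta_j'$ on the balls $B(p,s)$ of that class. Take $\eta_1=\frac1{10}$, and take $\eta_{j+1}$ to be so small a multiple of $\eta_j'$ that the later steps destroy at most half of this bound. After the last step (\ref{chop}) holds.

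The hypersurfaces $D_\pm:=\{(x,\tau)\in M\times\R;\ F(x)=\pm\tau^2\}$ are the doubles of $\{\pm F\geq0\}$. Since $\{F=0\}$ is a closed $3$-manifold, $\e(D_+)+\e(D_-)=2\e(M)$. The defining function $G=F\mp\tau^2$ has bounded Hessian and satisfies $|\nabla G|\geq c$ on $D_\pm$, so $D_\pm$ has bounded curvature. Flowing along $\nabla G/|\nabla G|^2$ for a time $c$ also shows that the part of $D_\pm$ lying over a set $P\subset M$ has volume at most $C\Vol N_1(P)$.

As $D_+$ lies over $M\setminus Y$, its unit balls have volume at most $Cv$ by Bishop--Gromov. Using (F4), fix a universal $v$ such that $\e(D_+)=0$. Then by (\ref{cgb}),
$$2|\e(M)|=|\e(D_-)|\leq C\Vol(D_-)\leq C\Vol N_3(Y).$$
By Bishop--Gromov and (F3), $N_3(Y)\subset M^{(g)}_{>\delta}$ for all $\delta$ below a universal constant. The lemma follows.
\end{proof}

\subsection{Blow-ups}

\begin{lemme}\label{blowup}
If $X$ is a closed oriented $4$-manifold with $\e(X)\neq0$, then $$\minvol(X\sharp k\CPb)\leq C(\minvol(X)+k).$$
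\end{lemme}

\begin{proof}
Take a nearly minimizing metric on $X$ and smooth it by (F2). By (F4) and (F3), some point has injectivity radius at least $c$. Remove a small ball of universal radius around it. By (F1), a cut-off in normal coordinates makes the metric a round cylinder of universal radius near the new boundary, and keeps the curvature bounded. Attach a chain of $k$ copies of $\CPb$ minus two balls, and then a ball. Each of these pieces is given a fixed metric which is the same cylinder near its boundary.
\end{proof}

\section{Minimal volume of Einstein $4$-manifolds}

\subsection{Preliminaries}
We isolate the two properties of Einstein metrics that the proof uses. This will let us treat complex surfaces without working on orbifolds.

\begin{definition}
A metric $g$ on a closed $4$-manifold is \emph{$A$-tame} if $\Ric_g\geq-3g$ and if, for all $x$ and all $s\in(0,1]$,
\begin{equation}\label{tame}
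\sup_{B(x,s)}|\Rm|\leq s^{-2}\quad\Longrightarrow\quad |\nabla^k\Rm|(x)\leq As^{-2-k}\ \text{ for }1\leq k\leq10.
\end{equation}
\end{definition}

If $g$ is Einstein on $B(x,s)$, then (\ref{tame}) holds with a universal $A$. This is the usual interior estimate for the Einstein equation, applied to $\exp_x^*g$, so it requires no bound on the injectivity radius.

\subsection{The linear bound}

\begin{theo}\label{general}
If $g$ is an $A$-tame metric on a closed $4$-manifold $M$, then
$$\minvol(M)\leq C(A)\,\E,\qquad\text{where }\ \E:=\int_M(1+|\Rm_g|)^2\,dvol_g.$$
\end{theo}

\begin{theo}\label{einstein}
If a closed $4$-manifold $M$ carries an Einstein metric, then $\minvol(M)\leq C\e(M)$.
\end{theo}

\begin{proof}
Scale the metric so that $\Ric=\pm3g$ or $\Ric=0$. It is then tame with a universal $A$. In the first case $|\Rm|\geq1$, so $\E\leq C\e(M)$ by (\ref{cgb}). In the second case $\E\leq2\Vol(M,g)+64\pi^2\e(M)$, and we can scale the volume down to zero.
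\end{proof}

The rest of this section proves Theorem \ref{general}. Constants may now depend on $A$.

\subsection{A curvature scale}
Put $a:=(1+|\Rm|)^{-1/2}$, so that $\E=\int_Ma^{-4}$. Choose points $y_1,y_2,\dots$ successively, writing $a_i:=a(y_i)$ and $d_i:=\dist(y_i,\cdot)$: the point $y_i$ minimizes $a$ on the compact set
$$\{y;\quad d_j(y)\geq a(y)+a_j\ \text{ for all }j<i\}.$$
After finitely many steps this set is empty, and we stop. The balls $B(y_i,a_i)$ are disjoint. Define
$$r:=\min_i\sqrt{d_i^2+a_i^2}.$$
This function is positive and $1$-Lipschitz, and $r(y_i)=a_i$.

\begin{lemme}\label{scale}
We have $r<3$, $|\Rm|\leq5r^{-2}$, and $|\nabla^k\Rm|\leq Cr^{-2-k}$ for $k\leq10$. Moreover, the volume ratios $\theta_i:=a_i^{-4}\Vol B(y_i,a_i)$ satisfy $\sum_i\theta_i\leq C\E$.
\end{lemme}

\begin{proof}
Given $y$, let $i$ be the first index with $d_i(y)<a(y)+a_i$. Then $y$ was a candidate at step $i$, so $a_i\leq a(y)$ and $r(y)^2\leq5a(y)^2$. This gives the first two bounds. It follows that $|\Rm|\leq9r(x)^{-2}$ on $B(x,r(x)/4)$, and (\ref{tame}) gives the third.

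In particular $|\nabla\Rm|\leq Ca_i^{-3}$ on $B(y_i,a_i/2)$, so $1+|\Rm|\geq\frac12a_i^{-2}$ on $B(y_i,ca_i)$. By Bishop--Gromov, $\int_{B(y_i,a_i)}a^{-4}\geq c\theta_i$. Now sum over $i$.
\end{proof}

The next proposition is the heart of the proof. Laplacians are taken in the sense of distributions, and functions are identified with measures by means of $dvol_g$.

\begin{prop}\label{key}
The distributions $\Delta r^2$ and $\Delta r^{-2}$ are signed measures, and the measure
$$\mu:=r^{-4}\,|\Delta r^2-8|+|\Delta r^{-2}|+|\Rm|^2$$
satisfies $\mu(M)\leq C\E$.
\end{prop}

\begin{proof}
Let $q:=2r^{-2}+8r^{-4}(1-|\nabla r|^2)$. Almost everywhere on the set where $r^2=d_i^2+a_i^2$, we have $d_i<3$ and $1-|\nabla r|^2=a_i^2/(d_i^2+a_i^2)$. Hence $q\geq0$ and
$$\int_Mq\leq\sum_i\int_{B(y_i,3)}\Big(\frac{2}{d_i^2+a_i^2}+\frac{8a_i^2}{(d_i^2+a_i^2)^3}\Big).$$
Cut $B(y_i,3)$ along the spheres of radii $2^ka_i$, $k\geq0$. By Bishop--Gromov, the piece with outer radius $2^ka_i\leq6$ has volume at most $C\theta_i(2^ka_i)^4$, so it contributes at most $C\theta_i\big((2^ka_i)^2+4^{-k}\big)$. Both series are geometric, and Lemma \ref{scale} gives
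$$\int_Mq\leq C\sum_i\theta_i\leq C\E.$$

By Laplacian comparison, $\Delta d_i^2\leq2+6d_i\coth d_i\leq8+2d_i^2$. Thus each $d_i^2+a_i^2$ is a supersolution of $\Delta u=8+2u$, and so is their minimum $r^2$. In other words,
$$\nu:=8+2r^2-\Delta r^2$$
is a nonnegative measure. Since $r$ is positive and Lipschitz, the chain rule gives
\begin{equation}\label{chain}
\Delta r^{-2}=-r^{-4}\Delta r^2+8r^{-4}|\nabla r|^2=r^{-4}\nu-q.
\end{equation}
Integrating over $M$, we get $\int r^{-4}d\nu=\int q$. Finally, each of the first two terms of $\mu$ is at most $r^{-4}\nu+q$.
\end{proof}

\subsection{The conformal metric}
We describe the geometry at scale $r$ in tangent spaces, where there is no collapse. Let $\B_s\subset\R^4$ be the ball of radius $s$ about $0$. For $x\in M$, identify $T_xM$ isometrically with $\R^4$ and define on $\B_{1/4}$
$$\pi_x(w):=\exp_x(r(x)w),\qquad g_x:=r(x)^{-2}\pi_x^*g,\qquad r_x:=r(x)^{-1}\,r\circ\pi_x.$$
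The curvature of $g_x$ is at most $9$ in absolute value. By Rauch comparison, $\pi_x$ is a local diffeomorphism and $g_x$ is within a factor $2$ of the Euclidean metric. By Lemma \ref{scale} and (F1), $g_x$ is bounded in $C^{10}$. The function $r_x$ is $1$-Lipschitz for $g_x$, and $r_x(0)=1$.

Next we smooth $r$ in a way that does not change it on a flat cone. Let $\sigma\in(0,\frac1{100})$ be a small constant. Let $\varphi\geq0$ be a smooth function on $[0,\infty)$ which is a positive constant near $0$ and vanishes on $[\sigma,\infty)$. Put
\begin{equation}\label{smoothing}
f(x):=\int_{T_xM}\varphi\Big(\frac{|w|}{r(\exp_xw)}\Big)\,r(\exp_xw)^{-3}\,dw.
\end{equation}
As $r$ is $1$-Lipschitz, only vectors with $|w|\leq2\sigma r(x)$ contribute, and $cr\leq f\leq Cr$. On $\R^4$ with $r(z)=|z|$, formula (\ref{smoothing}) gives a rotation invariant function which is homogeneous of degree $1$. We multiply $\varphi$ by a constant so that this function is $|z|$.

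On $\B_{1/8}$, the function $f_x:=r(x)^{-1}f\circ\pi_x$ is given by (\ref{smoothing}) applied to $(g_x,r_x)$. If $\sigma$ is small enough, the exponential map of $g_x$ at any $p\in\B_{1/8}$ is a diffeomorphism on the ball of radius $3\sigma$. Changing variables,
$$f_x(p)=\int\varphi\Big(\frac{|\exp_p^{-1}z|}{r_x(z)}\Big)\,r_x(z)^{-3}J(p,z)\,dz,$$
where the Jacobian $J$ is smooth and bounded in $C^8$, as is $\exp_p^{-1}z$. Derivatives in $p$ never fall on $r_x$. Hence $f$ is smooth and $\|f_x\|_{C^8(\B_{1/8})}\leq C$. Now set
$$\hat g:=f^{-2}g,\qquad t:=\log f.$$
We have $\pi_x^*\hat g=f_x^{-2}g_x$ and $t\circ\pi_x=\log f_x+\log r(x)$. Therefore
\begin{equation}\label{bounded}
\text{$\pi_x^*\hat g$, its inverse, and $t\circ\pi_x-t(x)$ are bounded by $C$ in $C^8(\B_{1/8})$.}
\end{equation}
In particular $|\sec_{\hat g}|\leq C$.

\subsection{Necks}

\begin{definition}
A point $x$ is an \emph{$\epsilon$-neck point} if, for the metric $\hat g$, we have $|\nabla t|(x)>\frac12$ and all sectional curvatures at $x$ of the level set of $t$ lie in $(1-\epsilon,1+\epsilon)$. Let $Z_\epsilon$ be the closed set of all other points.
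\end{definition}

\begin{lemme}\label{criterion}
For every $\epsilon>0$ there is $\eta=\eta(\epsilon,A)>0$ such that, with $B_x:=B_g(x,r(x)/20)$,
$$\mu(B_x)\geq\eta\Vol(B_x,\hat g)\quad\text{for all }x\in Z_\epsilon.$$
\end{lemme}

\begin{proof}
Let $\mu_x$ be the measure defined like $\mu$ from $(g_x,r_x)$. Each term of $\mu$ is scale invariant, so $\mu_x$ is the pull-back of $\mu$ by the local diffeomorphism $\pi_x$. We count preimages as in \cite{CGT82}. Suppose that $z\in B_x$ has $m$ preimages in $\B_{1/20}$. Any $z'\in B_x$ is joined to $z$ by a path of length less than $r(x)/10$. By the Gauss lemma this path lifts to $\B_{1/4}$ from each of the $m$ preimages, and the lifts have distinct endpoints. So every point of $B_x$ has at least $m$ preimages in $\B_{1/4}$, whence $m\Vol(B_x,g)\leq Cr(x)^4$. Consequently
$$\mu_x(\B_{1/20})\leq C\,\frac{\mu(B_x)}{\Vol(B_x,\hat g)}.$$

If the lemma fails, there is thus a sequence of $A$-tame manifolds and points $x\in Z_\epsilon$ with $\mu_x(\B_{1/20})\to0$. Along a subsequence, $g_x$ converges in $C^9$ and $r_x$ converges uniformly on $\B_{1/20}$. The limit metric is flat and is written in normal coordinates, so it is Euclidean. The limit function $r_\infty$ is positive, and it satisfies
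$$\Delta r_\infty^2=8,\qquad\Delta r_\infty^{-2}=0$$
weakly. Hence it is smooth, and the first equality in (\ref{chain}) gives $|\nabla r_\infty|=1$. So $u=r_\infty^2$ satisfies $|\nabla u|^2=4u$, and by Bochner's formula
$$|\Hess u|^2=\tfrac12\Delta|\nabla u|^2=16=\tfrac14(\Delta u)^2.$$
This forces $\Hess u=2\,\mathrm{Id}$. Using $|\nabla u|^2=4u$ again, $r_\infty(z)=|z-z_0|$ for some $z_0\in\R^4$.

By the normalization of $\varphi$, $f_x\to|z-z_0|$ pointwise near $0$, hence in $C^7$. The metric $|z-z_0|^{-2}dz^2$ is the unit cylinder $S^3\times\R$, with $\log|z-z_0|$ as height function. So $x$ is eventually an $\epsilon$-neck point, a contradiction.
\end{proof}

To shorten a neck we must identify its two ends, with bounds that do not depend on its length or its fundamental group. The next lemma does this. It belongs to the circle of equivariant sphere theorems \cite{GKR74} and of Hamilton's normal necks \cite{Ham97}. We prove it with the familiar map given by first eigenfunctions (compare \cite{Pet99}).

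\begin{lemme}\label{round}
For every $\Lambda$ there is $\epsilon\in(0,\frac14)$ with the following property. Let $h_t$, $t\in[0,L]$, be a smooth family of metrics on a closed connected $3$-manifold $\Sigma$, with $|\sec-1|<\epsilon$ and $|\nabla^k\Rm|\leq\Lambda$ for $k\leq4$. Then there are a space form $(S^3/\Gamma,h)$ of curvature $1$ and a smooth family of diffeomorphisms $\phi_t:\Sigma\to S^3/\Gamma$ such that $\|\phi_t^*h-h_t\|_{C^2(h_t)}\leq\frac12$.
\end{lemme}

\begin{proof}
Lift $h_t$ to the universal cover $\tilde\Sigma$, which is compact, and let $\Gamma$ be the deck group. By Klingenberg's injectivity radius estimate and Cheeger--Gromov compactness, each $(\tilde\Sigma,h_t)$ is, up to a diffeomorphism, as $C^4$-close to the unit sphere as we like when $\epsilon$ is small. The spectrum of the unit sphere begins with $0,3,8$, and the eigenspace of $3$ is spanned by the four coordinate functions. So for small $\epsilon$, the numbers $1$ and $5$ are not eigenvalues of $(\tilde\Sigma,h_t)$, and the eigenfunctions with eigenvalue between them span a $4$-dimensional space $E_t$. By elliptic estimates, if $u=(u_1,\dots,u_4)$ is any $L^2$-orthonormal basis of $E_t$, then $u/|u|$ is $C^3$-close to an isometry of the sphere. It is therefore a diffeomorphism $\tilde\Sigma\to S^3$, and it pulls back the round metric to one within $\frac12$ of $h_t$ in $C^2$.

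Because of the spectral gaps, the spaces $E_t$ form a smooth Euclidean vector bundle over $[0,L]$, on which $\Gamma$ acts by isometries. Average a metric connection over $\Gamma$, and let $u_t$ be a parallel orthonormal frame. In this frame $\Gamma$ acts through a representation $\Gamma\to O(4)$ which does not depend on $t$. The maps $u_t/|u_t|$ are equivariant, so they descend to the required $\phi_t$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{general}]
All metric notions now refer to $\hat g$. By (\ref{bounded}), wherever $|\nabla t|>\frac12$ the level sets of $t$ satisfy $|\nabla^k\Rm|\leq\Lambda$ for $k\leq4$, with $\Lambda=\Lambda(A)$. Fix the corresponding $\epsilon$ of Lemma \ref{round} and write $Z:=Z_\epsilon$.

\emph{Step 1: the volume near $Z$.} Choose a maximal family of points $x_j\in Z$ for which the sets $B_{x_j}$ are disjoint. Each $B_x$ lies between the $\hat g$-balls of radii $c$ and $C$ about $x$. So the $\hat g$-balls of radius $2C+20$ about the $x_j$ cover $N_{20}(Z)$. By Bishop--Gromov, Lemma \ref{criterion} and Proposition \ref{key},
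\begin{equation}\label{body}
\Vol N_{20}(Z)\leq C\sum_j\Vol B_{x_j}\leq C\mu(M)\leq C\E.
\end{equation}

\emph{Step 2: the rest consists of necks.} Call a connected component of a slab $t^{-1}([j,j+1])$, $j\in\mathbb Z$, a \emph{block} if it does not meet $Z$. Off $Z$, the vector field $\nabla t/|\nabla t|^2$ has length less than $2$. Its flow identifies each block with $\Sigma\times[j,j+1]$, where $\Sigma$ is closed and connected and $t$ is the second coordinate. There are finitely many blocks, because they contain disjoint balls of radius $c$. Two blocks can meet only when the top of one is the bottom of the other. So the union of all blocks is a disjoint union of \emph{necks} $\Sigma\times[j,j+L]$, with $L$ a positive integer.

Suppose that $\dist(x,Z)>10$. Within distance $10$ of $x$, the level set through $x$ is smooth and has curvature greater than $\frac34$. By the Bonnet--Myers argument, its component through $x$ is closed and lies within distance $4$ of $x$. Flowing this component for a time at most $1$ in either direction, we stay within distance $6$ of $x$. Thus every component of a slab which contains $x$ is a block, and $x$ is interior to a neck.

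In particular, the boundary of each neck is within distance $10$ of $Z$. Hence $N_{20}(Z)$ contains the complement of the necks, and also the first and last blocks of every neck.

\emph{Step 3: shortening the necks.} Consider a neck with $L\geq3$, and write it as $\Sigma\times[0,L]$. Apply Lemma \ref{round} to the metrics $h_t$ induced on its slices. Choose a smooth map $\lambda:[0,L]\to[0,L]$ equal to $0$ on $[0,1]$ and to $L$ on $[L-1,L]$. Choose a diffeomorphism $\tau:[0,L]\to[0,3]$ of slope $1$ on these two intervals. Then
$$\Phi(p,t):=\big(\phi_{\lambda(t)}(p),\tau(t)\big)$$
is a diffeomorphism from the neck onto $S^3/\Gamma\times[0,3]$. Let $g_{\rm cyl}:=\Phi^*(h+d\tau^2)$. This metric has $|\sec|\leq1$, and its volume is $3\Vol(S^3/\Gamma,h)\leq C\Vol(\Sigma\times[0,1],\hat g)$.

On the first block, $g_{\rm cyl}=\phi_0^*h+dt^2$. There, both $g_{\rm cyl}$ and $\hat g$ are uniformly equivalent to $h_0+dt^2$ and are bounded in $C^2$ with respect to it. For $g_{\rm cyl}$ this is Lemma \ref{round}. For $\hat g$ it follows from (\ref{bounded}), since we flow for a time at most $1$. So a fixed cut-off function of $t$ interpolates from $\hat g$ to $g_{\rm cyl}$ across this block, with bounded curvature and comparable volume. We do the same on the last block, and we use $g_{\rm cyl}$ in between.

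After doing this on every neck with $L\geq3$, we have a metric on $M$ with $|\sec|\leq C$ and volume at most $C\Vol(N_{20}(Z),\hat g)$. We conclude by (\ref{body}).
\end{proof}

\section{Minimal volume of complex surfaces}

\subsection{Preliminaries}
A closed complex surface $S$ of nonnegative Kodaira dimension is diffeomorphic to $X\sharp k\CPb$, where $X$ is its minimal model, and $\e(S)=\e(X)+k$. We use the following descriptions of $X$; see \cite{BHPV04} for the classification.

If $X$ is of general type, then $0<c_1^2(X)\leq3\e(X)$. Moreover, $X$ is the minimal resolution of an orbifold $X'$ with finitely many singular points, each of the form $\mathbb C^2/\Gamma$ with $\Gamma\subset SU(2)$. This orbifold has a K\"ahler metric $g'$ with $\Ric=-g'$ and volume $2\pi^2c_1^2(X)$ \cite{Aub76,Yau78,Kob85}. The minimal resolution $Y$ of $\mathbb C^2/\Gamma$ has a nonflat Ricci-flat metric $g_Y$ with $\partial^j(g_Y-g_0)=O(|z|^{-4-j})$ at infinity for all $j$, where $g_0$ is the Euclidean metric \cite{Kro89}, \cite[Section 3]{Joy01}.

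If $X$ has Kodaira dimension $0$ or $1$, then $\e(X)=12d$ with $d\geq0$, and $X$ is diffeomorphic to the fiber sum of an elliptic surface $X_0$ of Euler characteristic zero with $d$ copies of the rational elliptic surface $E(1)$. The result does not depend on the fiber-preserving, orientation-reversing gluing maps. One can take $X_0$ to be an orbifold bundle over a closed $2$-orbifold, whose fiber is a flat torus $(T^2,\gamma)$ and whose structure group acts by isometries. See \cite{FM94}, \cite[Section 8.3]{GS99} and \cite[Section 5]{LeB99}.

\subsection{The linear bound}

\begin{theo}\label{surfaces}
Every closed complex surface $S$ of nonnegative Kodaira dimension satisfies $\minvol(S)\leq C\e(S)$.
\end{theo}

\begin{proof}
\emph{General type.} By Lemma \ref{blowup} it suffices to treat $X$. We desingularize $g'$, as in \cite{LeB01}, and check that the result is tame. Below, $\rho\to0$, and the symbols $O$ and $o$ may depend on $X$.

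At each singular point, choose $\Gamma$-equivariant holomorphic coordinates $z$ in which $g'=g_0+O(|z|^2)$. Dilations of $\mathbb C^2/\Gamma$ lift to $Y$. Let $g_Y^\rho$ be $\rho^8$ times the pull-back of $g_Y$ by $z\mapsto\rho^{-4}z$. Let $\psi:=\psi_0(\log|z|/\log\rho)$, where $\psi_0$ is a fixed cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define a metric on $X$ by
$$g_\rho:=\psi g'+(1-\psi)g_Y^\rho$$
near the exceptional curves, and by $g'$ elsewhere. It is Einstein outside the annuli $\rho^2\leq|z|\leq\rho$. For $\rho^2/2\leq|z|\leq2\rho$ we have
$$\partial^j(g'-g_0)=O(|z|^{2-j}),\qquad\partial^j(g_Y^\rho-g_0)=O(\rho^4|z|^{2-j}),$$
and $\partial^j\psi=o(|z|^{-j})$ for $j\geq1$. So in this region $\Ric_{g_\rho}=-\psi g_\rho+o(1)$ and $|\nabla^j\Rm|=O(|z|^{-j})$. For small $\rho$ it follows that $-2g_\rho\leq\Ric\leq g_\rho$ on $X$, and that
\begin{equation}\label{annulus}
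|\nabla^j\Rm|\leq|z|^{-2-j}\qquad\text{for }j\leq10\text{ and }\rho^2/2\leq|z|\leq2\rho.
\end{equation}

Suppose that $|\Rm|\leq s^{-2}$ on $B(x,s)$. If $B(x,s/10)$ misses the annuli, the estimate for Einstein metrics gives (\ref{tame}). Otherwise this ball contains a point with $|z|=\ell\in[\rho^2,\rho]$. As $g_Y$ is not flat, within distance $2\ell$ of that point the curvature reaches the order $\rho^{-8}$, which exceeds $\ell^{-2}$. This forces $s<3\ell$. Then $\ell/2\leq|z(x)|\leq2\ell$, so $|z(x)|>s/6$, and (\ref{annulus}) gives (\ref{tame}).

Thus $g_\rho$ is tame with a universal $A$ when $\rho$ is small. Its volume tends to $2\pi^2c_1^2(X)\leq6\pi^2\e(X)$ and its Ricci curvature is universally bounded. So $\E\leq C\e(X)$ by (\ref{cgb}), and Theorem \ref{general} applies.

\emph{Kodaira dimension $0$ or $1$.} Let $m:=d+k\leq\e(S)$, and let $W$ be $X_0$ with neighborhoods $D^2\times T^2$ of $m$ regular fibers removed. We obtain $S$ from $W$ by gluing in $d$ copies of $E(1)\setminus(D^2\times T^2)$ and $k$ copies of $(D^2\times T^2)\sharp\CPb$. Fix once and for all a flat metric $\gamma_0$ on $T^2$ and, on each of these two pieces, a metric equal to $ds^2+d\theta^2+\gamma_0$ near the boundary $S^1\times T^2$.

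A metric on the base and a connection give a metric on $W$ with flat, totally geodesic fibers. We choose them so that this metric is $ds^2+d\theta^2+\gamma$ near $\partial W$. Multiply it by $\delta^2$ along the fibers. By O'Neill's formulas, the curvature stays bounded by some $\Lambda^2$ as $\delta\to0$, where $\Lambda$ depends on $W$ (as in \cite[Section 5]{LeB99}). After multiplying the whole metric by $\Lambda^2$, we have $|\sec|\leq1$ and volume $O(\delta^2)$ on $W$.

Join each component of $\partial W$ to its piece by a collar with a metric $ds^2+\alpha(s)^2d\theta^2+\gamma_s$, where the $\gamma_s$ are translation invariant. First move slowly from $\Lambda^2(d\theta^2+\delta^2\gamma)$ to $d\theta^2+\delta^2\gamma_0$. This can be done with $|\sec|\leq1$ over a length independent of $\delta$, so it costs a volume $O(\delta^2)$. Then take $\alpha=1$ and $\gamma_s=e^{2b(s)}\gamma_0$, where $b$ rises from $\log\delta$ to $0$ with slope $1$, smoothed in a fixed way at both ends. This part has $|\sec|\leq C$ and volume at most $C$.

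The resulting metric on $S$ has $|\sec|\leq C$ and volume at most $Cm+O(\delta^2)$. Letting $\delta\to0$ gives $\minvol(S)\leq Cm\leq C\e(S)$.
\end{proof}

\end{document}
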